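\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Da}{\mathcal D}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Ca}{\mathcal C}
\newcommand{\Ba}{\mathcal B}
\newcommand{\Ga}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A lattice Bernoulli problem]{Optimal regularity and facet structure of a lattice Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

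\begin{abstract}
We determine the regularity and the fine structure of the free boundary in the scaling limit of the one-phase problem on $\Z^2$. The limit is a Bernoulli problem whose anisotropy jumps at every rational direction. With no geometric assumption on the data, we show that the free boundary of the least supersolution consists of finitely many immersed $C^{1,\frac12}$ curves, and that the exponent is optimal. Their convex parts are locally copies of one complete devil's staircase: the rational facets cover them up to a Cantor set whose dimension is a universal number in $[\frac58,\frac34]$. We also obtain an explicit formula for the limit shape of the planar boundary sandpile.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the planar free boundary problem
\begin{equation}\label{e.main}
\begin{cases}
\Delta u=0&\text{in }\{u>0\},\\
|\nabla u|=e^{h(\arg\nabla u)}&\text{on }\partial\{u>0\},
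\end{cases}
\end{equation}
with the following discontinuous anisotropy. Call $\alpha\in\R$ a \emph{rational angle} if $e^{i\alpha}=q/|q|$ for a primitive vector $q\in\Z^2$, and write $N_\alpha=|q|$. With $X_n$ the simple random walk on $\Z^2$, we set
\begin{equation}\label{e.h}
h(\alpha)=\sum_{j\ge1}\mathfrak m(jq),\qquad \mathfrak m(x)=\sum_{n\ge1}\frac{\mathbb P(X_n=x)}{n},
\end{equation}
and $h=0$ at all other angles.

Feldman and Smart \cite{FS} derived \eqref{e.main} as the scaling limit of a lattice model for a drop advancing over a patterned surface (see Section \ref{s.lattice}). For convex data they proved that the limiting drop is convex and has a facet in every rational direction. This leaves two basic questions. How regular is a free boundary whose boundary condition jumps on a dense set of directions? Do the facets fill out the boundary, or is there a curved part of positive length? To our knowledge no H\"older modulus for the normal was known, and the second question was undecided, even when the data is a disc. We answer both questions in the plane.

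\subsection{Main results}
We work with \emph{minimal solutions} of \eqref{e.main} in an open set $W\subset\R^2$. These are supersolutions which cannot be lowered on a compact set (Definition \ref{d.minimal}). Throughout, $\Omega=\{u>0\}$, and the free boundary $\Gamma=\partial\Omega\cap W$ is assumed to be compact. The main example is the least supersolution in $W=\R^2\setminus K$ which equals a positive constant on a compact set $K$.

\begin{theorem}\label{t.reg}
Let $u$ be a minimal solution of \eqref{e.main}. Then $\Gamma$ is the union of finitely many immersed closed $C^{1,\frac12}$ curves. Near each point of $\Gamma$, the set $\Omega$ is either one side of a $C^{1,\frac12}$ graph, or the union of two disjoint such domains which are tangent at that point. In each of these domains $u$ is $C^{1,\frac12}$ up to the boundary.
\end{theorem}

The shape of these curves is governed by the \emph{comb}
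\[
\Da=\{\theta+it:\ t>h(\theta)\},
\]
which is the upper half-plane $\Hp$ with a vertical slit removed at each rational angle. Let $\Phi:\Hp\to\Da$ be a conformal map with $\Phi(w+2\pi)=\Phi(w)+2\pi$. It extends continuously to $\R$, and $\Theta=\Re\Phi|_\R$ is nondecreasing. For rational $\alpha$ put $I_\alpha=\Theta^{-1}(\alpha)$, and let $\Ca=\R\setminus\bigcup_\alpha\operatorname{int}I_\alpha$.

\begin{theorem}\label{t.stair}
The function $\Theta$ is $\frac12$-H\"older continuous and has these properties.
\begin{enumerate}
\item[(i)] $cN_\alpha^{-16/5}\le|I_\alpha|\le CN_\alpha^{-8/3}$ for every rational angle $\alpha$.
\item[(ii)] $\frac58\le\dim_H\Ca\le\frac34$. In particular $\Ca$ has measure zero.
\item[(iii)] $|\Theta(\xi)-\alpha|\ge c_\alpha\dist(\xi,I_\alpha)^{1/2}$ for $\xi$ near $I_\alpha$, with $c_\alpha>0$.
\end{enumerate}
\end{theorem}

Orient the curves in Theorem \ref{t.reg} with $\Omega$ on the left. We call an open arc a \emph{staircase} if the angle of its inner normal, as a function of arc length, is locally of the form $\Theta\circ g$ with $g$ an increasing $C^1$ diffeomorphism.

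\begin{theorem}\label{t.structure}
After finitely many points are removed, each curve in Theorem \ref{t.reg} splits into arcs of three kinds: straight segments, analytic arcs along which $\Omega$ is strictly concave and $|\nabla u|=1$, and staircases. For the least supersolution outside a convex body $K$, the whole free boundary is a staircase.
\end{theorem}

Thus the rational facets cover every staircase up to a set of dimension exactly $\dim_H\Ca$. The free boundary leaves each of these facets like $s^{3/2}$, so it is not $C^{1,\gamma}$ there for any $\gamma>\frac12$. For convex $K$, a finite covering shows that the facet with normal angle $\alpha$ has length comparable to $|I_\alpha|$, uniformly in $\alpha$.

Our last result concerns the boundary sandpile of Aleksanyan and Shahgholian \cite{AS}. Write $\Delta_{\Z^2}v(x)=\sum_{y\sim x}(v(y)-v(x))$ and $Q_0=\frac12e^{\mathfrak m(0)/2}$. Up to normalization, the odometer of a point mass is the least function $v_n:\Z^2\to[0,\infty)$ with
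\begin{equation}\label{e.sand}
\Delta_{\Z^2}v_n+2\pi Q_0n\,\delta_0\le 1_{\{v_n=0\}}.
\end{equation}

\begin{theorem}\label{t.sand}
The closed curve
\[
Z_*(\xi)=-i\int_{i\infty}^{\xi}e^{i\Phi(w)}\,dw,\qquad \xi\in\R/2\pi\Z,
\]
is a $C^{1,\frac12}$ staircase bounding a convex domain $\Omega_*$. As $n\to\infty$, the functions $v_n(nz)/(Q_0n)$ converge locally uniformly in $z\neq0$ to the Green function of $\Omega_*$ with singularity $-\log|z|$, extended by zero.
\end{theorem}

\subsection{Ideas of the proof}

\subsubsection{A subharmonic function of the gradient}
We use the classical logarithmic hodograph $f=\arg\nabla u+i\log|\nabla u|$, which is holomorphic. The free boundary condition says that $f$ takes its boundary values on $\partial\Da$. For the linearized problem with a single exceptional direction, Feldman and Huang \cite{FH} proved $C^{1,\frac12}$ regularity in the plane by Lewy's device: the imaginary part of the squared complex gradient vanishes on the boundary. For a dense family of slits the corresponding quantity is $G(f)$, where $G=\Im\Phi^{-1}$ is extended by zero outside $\Da$. It is subharmonic and vanishes on $\Gamma$, so $G(f)\le Cu$. By Bloch's theorem this implies a $C^{1/2}$ bound for $f$, provided that $G\ge cr^2$ somewhere in each small disc of radius $r$ in $\Hp$.

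\subsubsection{Barriers on Ford discs}
The last estimate depends on the arithmetic of the slits. We have $h(\alpha)\sim\frac\pi6N_\alpha^{-2}$, and the discs of diameter $N_\alpha^{-2}$ tangent to $\R$ at the rational angles are disjoint. One explicit formula gives a subsolution in each of these discs, and a supersolution on slightly larger sets which cover a strip. The proof uses the size of the constant, through $\frac{13}{25}<\frac\pi6<\frac{11}{21}$.

\subsubsection{The role of minimality}
Minimality excludes critical points of $u$ near $\Gamma$, which provides conformal coordinates without any a priori regularity. It also forces $|\nabla u|$ to reach the value $e^{h(\alpha)}$ on each facet of a convex arc. This yields $f=\Phi\circ g$ with $g$ analytic across the boundary.

\subsection{Motivations and literature}

\subsubsection{The lattice problem}\label{s.lattice}
Let $u_n:\Z^2\to[0,\infty)$ be the least function which equals $n$ on $nK$ and satisfies $\Delta_{\Z^2}u_n\le1_{\{u_n=0\}}$ elsewhere. We use the following results from \cite[Theorems 1.1--1.3]{FS}. If $K$ is a convex body, or is regular and strongly star-shaped, then $u_n(n\,\cdot)/n$ converges uniformly. The limit is the least supersolution, equal to $1$ on $K$, of the Bernoulli problem with boundary condition $H(\nabla u)=1$, where\footnote{The numbers $-\mathfrak m(x)$ are the Fourier coefficients of $\log(1-\frac12\cos\theta_1-\frac12\cos\theta_2)$. In the arXiv version of \cite{FS} the statement of Theorem 1.1 has plus signs in this logarithm. We use the signs which appear in its proof.}
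\[
H(p)^2=4|p|^2\exp\Big(-\sum_{x\in\Z^2,\ x\cdot p=0}\mathfrak m(x)\Big).
\]
It is continuous, compactly supported, and harmonic where positive outside $K$. Its support is convex when $K$ is convex. Since $H(p)=|p|/(Q_0e^{h(\arg p)})$, division by $Q_0$ gives \eqref{e.main}.

For the point source problem \eqref{e.sand}, it was shown in \cite{AS} that scaling limits exist along subsequences and have Lipschitz free boundaries.

\subsubsection{Discontinuous Bernoulli problems}
Discontinuous anisotropies also arise in periodic homogenization; see Caffarelli and Lee \cite{CL} and Feldman \cite{F}. The comparison principle for convex data is treated in \cite{FS,FP}. The exponent $\frac12$ occurs at the edge of an isolated facet in the work of Chang-Lara and Savin \cite{CS} on contact with a fixed boundary, and in the linearized problem of \cite{FH}. For the isotropic problem, Abedin, Feldman and Stinson \cite{AFS} recently proved that Perron's extremal solutions are one-sided energy minimizers, and obtained a structure theorem in the plane. Lemma \ref{l.inward} below is a version of their minimizing property. The blow-up and truncation arguments in Lemmas \ref{l.upper} and \ref{l.lower} follow ideas of Alt and Caffarelli \cite{AC}. Conformal maps onto combs are a standard tool in spectral theory; see \cite{EY}.

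\subsection{Outline}
Section \ref{s.prelim} contains the asymptotics of $h$ and the basic properties of minimal solutions. In Section \ref{s.comb} we estimate $G$ and prove Theorem \ref{t.stair}. Theorems \ref{t.reg}, \ref{t.structure} and \ref{t.sand} are proved in Sections \ref{s.reg}, \ref{s.structure} and \ref{s.sand}, respectively.

\section{Preliminaries}\label{s.prelim}

\subsection{Notations}
\begin{itemize}
\item We identify $\R^2$ with $\C$, and write $\omega=\theta+it$ and $w=\xi+i\eta$.
\item The letters $\alpha,\alpha'$ always denote rational angles, and $\sigma_\alpha=[\alpha,\alpha+ih(\alpha)]$ is the slit at $\alpha$.
\item $\Ha=\{re^{i\theta}:0\le r\le e^{h(\theta)}\}$ is the set of admissible gradients.
\item $B_r(z)$ is the open disc, and $B_r^+(\xi)=B_r(\xi)\cap\Hp$.
\item $c$ and $C$ are positive constants which may change from line to line.
\end{itemize}

\subsection{The anisotropy}

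\begin{lemma}\label{l.h}
We have $h(\alpha)>0$, and $N_\alpha^2h(\alpha)\to\pi/6$ as $N_\alpha\to\infty$.
\end{lemma}
\begin{proof}
Positivity is clear. The local limit theorem \cite[Chapter 2]{LL} states that $\mathbb P(X_n=x)=\frac2{\pi n}e^{-|x|^2/n}+O(n^{-2})$, uniformly over $x$ with $x_1+x_2\equiv n$ mod $2$. In the sum defining $\mathfrak m(x)$, the terms with $n\le|x|^{3/2}$ are $O(e^{-c|x|^{1/2}})$ by Azuma's inequality. The errors in the remaining terms add up to $O(|x|^{-3})$. Hence
\[
\mathfrak m(x)=(1+o(1))\int_0^\infty\frac{e^{-|x|^2/s}}{\pi s^2}\,ds=\frac{1+o(1)}{\pi|x|^2}.
\]
Now sum over $x=jq$.
\end{proof}

In particular, only finitely many slits per period exceed a given height. The set $\Ha$ is compact, and its interior is the unit disc.

\begin{lemma}\label{l.arith}
If $\alpha\ne\alpha'$ then $|\alpha-\alpha'|\ge(N_\alpha N_{\alpha'})^{-1}$. For every $\omega=\theta+it$ with $t>0$ small there is an $\alpha$ with
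\begin{equation}\label{e.cover}
N_\alpha^2|\omega-\alpha|^2\le\Big(\frac2{\sqrt3}+Ct\Big)t .
\end{equation}
\end{lemma}
\begin{proof}
Two nonparallel lattice vectors have determinant at least $1$ in absolute value, which gives the first claim. For the second, let $\phi$ be the angle between $q$ and $e^{i\theta}$. The quadratic form $q\mapsto|q|^2(t^{-1}\sin^2\phi+t\cos^2\phi)$ has determinant $1$. By Hermite's bound it is at most $2/\sqrt3$ at some primitive $q$, and we may take $|\phi|\le\pi/2$. Then $\sin^2\phi\le2t$, so $\phi^2\le(1+Ct)\sin^2\phi$ and $\cos^2\phi\ge1-2t$.
\end{proof}

\subsection{Minimal solutions}

\begin{definition}\label{d.minimal}
A continuous function $v\ge0$ is a \emph{supersolution} of \eqref{e.main} if it is superharmonic in $\{v>0\}$, and $\nabla\varphi(z)\in\Ha$ whenever a smooth $\varphi$ touches $v$ from below at a point $z$ with $v(z)=0$. A supersolution $u$ in $W$ is a \emph{minimal solution} if it is harmonic in $\{u>0\}$ and no other supersolution $v\le u$ agrees with $u$ outside a compact subset of $W$.
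\end{definition}

\begin{remark}\label{r.basic}
Replacing $\varphi$ by $(1-\ep)\varphi+M\varphi^2-|\cdot-z|^2$ with $M$ large shows that it suffices to test with strict contact and $\Delta\varphi(z)>0$. Since $\Ha$ is closed, locally uniform limits of supersolutions are therefore supersolutions. The minimum of two supersolutions is also one. Finally, suppose that $u$ is a supersolution and $v$ is continuous with $0\le v\le u$. Then the supersolution property of $v$ needs to be checked only in $\{v<u\}$, because at other points a test function for $v$ is also one for $u$.
\end{remark}

From now on $u$ is a minimal solution with compact free boundary.

\begin{lemma}\label{l.linear}
If $z\in\Omega$ and $d=\dist(z,\Gamma)$ is small, then $cd\le u(z)\le Cd$ and $|\nabla u(z)|\le C$.
\end{lemma}
\begin{proof}
By Harnack's inequality and comparison in $B_d(z)\setminus B_{d/2}(z)$, the function $cu(z)\log(d/|\cdot-z|)$ touches $u$ from below at a nearest point of $\Gamma$. As $\Ha$ is bounded, $u(z)\le Cd$. The gradient bound follows.

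The function $\varphi=\frac d4\log_+(4|\cdot-z|/d)$ is a supersolution. If $u(z)/d$ were small, Harnack's inequality would give $u<\varphi$ on $\partial B_{d/2}(z)$. Replacing $u$ by $\min\{u,\varphi\}$ in this disc would contradict minimality.
\end{proof}

\begin{lemma}\label{l.inward}
If $\psi$ is Lipschitz, has compact support in $W$, and $0\le\psi\le u$, then
\begin{equation}\label{e.inward}
|\{\psi=u>0\}|\le\int|\nabla\psi|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Choose smooth open sets with $\operatorname{supp}\psi\subset O'\Subset O\Subset W$. Let $v$ minimize
\[
J(v)=\int_O|\nabla v|^2+|\{v>0\}\cap O'|
\]
over $u+H^1_0(O\cap\Omega)$. Since $u$ is harmonic in $\Omega$, passing to $\min\{v_+,u\}$ does not increase $J$, so we may assume $0\le v\le u$.

If $\hat v$ is the harmonic replacement of $v$ in a disc $B\subset O\cap\Omega$, then $\int_B|\nabla(v-\hat v)|^2\le|B|$. By Morrey's iteration $v$ is continuous in $O\cap\Omega$. It is harmonic in $\{v>0\}\cap O$ and in $(O\cap\Omega)\setminus\overline{O'}$, so it attains its data on $\partial O\cap\Omega$. At $\Gamma$ it is squeezed between $0$ and $u$. Thus $v$, extended by $u$, is continuous in $W$.

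Suppose that $\varphi$ touches $v$ from below at $z\in O\cap\Omega$, with $v(z)=0$ and $|\nabla\varphi(z)|>1$. We may assume that the contact is strict and $\Delta\varphi>0$. For small $\ep$ let $\chi=(\varphi+\ep-v)_+$ near $z$, and $\chi=0$ elsewhere. Integration by parts gives
\[
J(v+\chi)-J(v)\le|\{\chi>0,\ v=0\}|-\int|\nabla\chi|^2-2\int\chi\Delta\varphi<0,
\]
because $|\nabla\chi|=|\nabla\varphi|>1$ almost everywhere on $\{\chi>0,\ v=0\}$. This is impossible. By Remark \ref{r.basic}, $v$ is a supersolution, so $v=u$. Now $J(u)\le J(u-\psi)$ and $\int\nabla u\cdot\nabla\psi=0$ give \eqref{e.inward}.
\end{proof}

\section{Estimates on the comb}\label{s.comb}

The map $\omega\mapsto e^{i\omega}$ sends $\Da$ onto a punctured disc with radial slits. With the origin added, this is a starlike domain with locally connected boundary. The following facts are therefore standard \cite{EY,P}. The map $\Phi$ exists and is continuous on $\overline\Hp$, and $\Re\Phi'>0$. The function $G$, equal to $\Im\Phi^{-1}$ in $\Da$ and to $0$ elsewhere, is continuous, subharmonic and $2\pi$-periodic on $\C$. Its Laplacian $\Delta G$ is the image under $\Phi$ of Lebesgue measure on $\R$. In particular $|I_\alpha|=\Delta G(\sigma_\alpha)$. Testing with a cutoff gives
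\begin{equation}\label{e.mass}
\Delta G(B_r(\omega))\le C\sup_{B_{2r}(\omega)}G .
\end{equation}

\subsection{A barrier for one slit}
For $k>\frac12$ consider the ellipse
\[
E_k=\{\theta+it:\ k^2\theta^2<t(k-(2k-1)t)\}\subset\Hp .
\]
It contains the \emph{model slit} $\{it:0<t\le\frac12\}$.

\begin{lemma}\label{l.model}
Let $(\beta,k)=(\frac85,\frac{21}{20})$ or $(\frac43,\frac9{10})$. There is a continuous function $F$ on $\Hp$ with the following properties.
\begin{enumerate}
\item[(a)] $F=0$ on the model slit. Elsewhere $F$ is positive and $C^1$.
\item[(b)] $F<t^\beta$ in $E_k$, and $F=t^\beta$ outside $E_k$.
\item[(c)] In $E_k$ minus the model slit, $F$ is subharmonic if $\beta=\frac85$ and superharmonic if $\beta=\frac43$.
\item[(d)] For fixed $t\in(0,\frac12)$, $F$ is comparable to $|\theta|$ as $\theta\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Off the model slit use the conformal coordinate $a+ib=\sqrt{1+2i\omega}$ with $b>0$. Then $\theta=ab$ and $t=\frac12(1-a^2+b^2)$, and $b$ vanishes continuously on the slit. Put $y=b^2/t$. Since $b^2$ is the positive root of $s^2+(1-2t)s=\theta^2$, we have $E_k=\{ky<1\}$. In $E_k$ define
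\[
F=t^\beta\,\frac{3\rho-\rho^3}2,\qquad\rho=\sqrt{ky}.
\]
Properties (a), (b) and (d) follow, since the cubic increases on $[0,1]$ and has value $1$ and derivative $0$ at $\rho=1$.

Let $\ep=\beta-\frac32$. Then $F$ is a positive multiple of $P=bt^{1+\ep}-\frac k3b^3t^\ep$. In the variables $(a,b)$ the function $t$ is harmonic, $|\nabla t|^2=a^2+b^2$ and $\nabla t\cdot\nabla b=b$. Hence
\[
\frac{\Delta P}{bt^\ep}=\ep\Big(1+\ep+\frac k3(1-\ep)y\Big)\frac{a^2}t+R(y),
\]
where
\[
R(y)=2(1+\ep-k)+\ep(1+\ep-2k)y+\frac k3\ep(1-\ep)y^2 .
\]
The first term has the sign of $\ep$. For $\ep=\frac1{10}$ and $k=\frac{21}{20}$ we get $R=\frac1{10}(1-y)+\frac{63}{2000}y^2$, which is positive because $y<1$. For $\ep=-\frac16$ and $k=\frac9{10}$ we get $R=-\frac1{360}(48-58y+21y^2)$, which is negative because $58^2<4\cdot48\cdot21$.
\end{proof}

We write $F_{\alpha,\lambda}(\omega)=\lambda^\beta F((\omega-\alpha)/\lambda)$. The model slit of this function has height $\lambda/2$. The definition of $E_k$ gives
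\begin{equation}\label{e.ellipses}
E_{21/20}\subset\{|\omega|^2<\tfrac{21}{22}t\},\qquad E_{9/10}\supset\{|\omega|^2<\tfrac{10}9t\}.
\end{equation}

\subsection{Growth estimates}
Since $\pi<\frac{22}7$, Lemma \ref{l.h} provides $\delta_0\in(0,1)$ such that $h(\alpha)\le\frac{11}{21}N_\alpha^{-2}$ whenever $N_\alpha^{-2}<\delta_0$. Define
\[
D_\alpha=\min\{N_\alpha^{-2},\delta_0\},\qquad\Ba_\alpha=\{|\omega-\alpha|^2<D_\alpha t\}.
\]
By Lemma \ref{l.arith} the discs $\Ba_\alpha$ are disjoint. The part of $\sigma_\alpha$ below height $\delta_0$ lies on the vertical diameter of $\Ba_\alpha$. Hence the open left and right halves of each $\Ba_\alpha$ are contained in $\Da$.

\begin{lemma}\label{l.G}
The following estimates hold:
\begin{align}
G(\omega)&\ge c\,t^{8/5}&&\text{if }0<t\le\delta_0/2\text{ and }\omega\notin\textstyle\bigcup_\alpha\Ba_\alpha,\label{e.G1}\\
G(\omega)&\ge c\,D_\alpha^{-2/5}|\theta-\alpha|\dist(\omega,\partial\Ba_\alpha)&&\text{if }\omega\in\Ba_\alpha,\label{e.G2}\\
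G(\omega)&\le C\,t^{4/3}&&\text{if }t>0.\label{e.G3}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{e.G1} take $\beta=\frac85$ and $\lambda_\alpha=\frac{22}{21}D_\alpha$. Let $\psi=F_{\alpha,\lambda_\alpha}$ in $\Ba_\alpha$, and $\psi=t^{8/5}$ outside the discs. The discs are locally finite in $\Hp$, so by Lemma \ref{l.model} and \eqref{e.ellipses}, $\psi$ is subharmonic in $\Hp$. Choose $\tau\in(\frac12\delta_0,\frac{11}{21}\delta_0)$ which is not the height of a slit or of a model slit. The model slits have height $\frac{11}{21}D_\alpha$, so $\psi$ vanishes on $\partial\Da\cap\{t\le\tau\}$. The line $t=\tau$ crosses finitely many slits per period, so $\psi\le CG$ on it by (d) and Hopf's lemma. The maximum principle in $\Da\cap\{t<\tau\}$ gives $\psi\le CG$ there.

For \eqref{e.G2}, translate and scale $\Ba_\alpha$ to $\{|\omega|^2<t\}$. The map $\zeta=-1/\omega-i$ sends each half-disc onto a quadrant, and $\zeta^2$ sends the boundary arc $\{\frac15\le t\le\frac12\}$ of the semicircle onto $[1,4]$. The harmonic measure of this arc in the half-disc is therefore at least
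\[
\frac{c\,|\Im\zeta^2|}{(1+|\zeta|^2)^2}\ge c\,|\omega|^4|\Im\zeta^2|=2c\,|\theta|\,(t-|\omega|^2).
\]
Here $t-|\omega|^2$ is at least half the distance to the circle. By \eqref{e.G1}, $G\ge cD_\alpha^{8/5}$ on the arc. Scaling back gives \eqref{e.G2}.

For \eqref{e.G3} take $\beta=\frac43$ and $\lambda_\alpha=\frac{26}{25}N_\alpha^{-2}$, and let $S=\min_\alpha F_{\alpha,\lambda_\alpha}$. Choose $\tau>0$ small and different from the heights of all slits and model slits. Since $\frac{10}9\cdot\frac{26}{25}>\frac2{\sqrt3}$, the rescaled ellipses cover the strip $\{0<t\le\tau\}$, by \eqref{e.cover} and \eqref{e.ellipses}. Since $\frac{13}{25}<\frac\pi6$ and every $h(\alpha)$ is positive, the part of each model slit in this strip lies in $\sigma_\alpha$.

By (b), $S<t^{4/3}$ in the strip. Near any of its points, $S$ is thus the minimum of the finitely many $F_{\alpha,\lambda_\alpha}$ whose open ellipses contain that point. So $S$ is positive and superharmonic in $\Da\cap\{t<\tau\}$. On the line $t=\tau$ the function $G$ is Lipschitz, so $G\le CS$ there by (d). The maximum principle gives \eqref{e.G3} for $t\le\tau$. For $t\ge\tau$ it follows from $G\le t$.
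\end{proof}

\begin{proposition}\label{p.holder}
Let $f$ be holomorphic in $\{0<\eta<\delta\}$. Suppose that $\Im f$ is bounded, $G(f)\le C\eta$ and $\Im f\ge-C\eta$. Then $f$ extends to a $\frac12$-H\"older function on bounded subsets of $\{0\le\eta\le\delta/2\}$.
\end{proposition}
\begin{proof}
We first claim that for each $T$ there is $c>0$ such that
\begin{equation}\label{e.disc}
\sup_{B_r(\omega_0)}G\ge cr^2\quad\text{whenever }B_r(\omega_0)\subset\{0<t<T\}.
\end{equation}
We may assume that $r$ is small. If $\Im\omega_0\ge\delta_0/4$, only finitely many slits per period come near the disc, and Hopf's lemma gives the stronger bound $cr$. Let $\Im\omega_0<\delta_0/4$. If $B_{r/2}(\omega_0)$ contains a point outside all the $\Ba_\alpha$, apply \eqref{e.G1} at that point, where $t\ge r/2$. Otherwise $B_{r/2}(\omega_0)$ lies in a single $\Ba_\alpha$. Then one of the points $\omega_0\pm r/4$ has $|\theta-\alpha|\ge r/4$, and \eqref{e.G2} proves the claim.

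Now let $0<\eta\le\delta/2$. By Bloch's theorem, $f(B_{\eta/2}(w))$ contains a disc of radius $r=c\eta|f'(w)|$. On this disc $G\le C\eta$ and $t\ge-C\eta$. Either $r\le2C\eta$, or the concentric disc of radius $r/2$ lies in $\Hp$ and \eqref{e.disc} gives $r^2\le C\eta$. In both cases $|f'(w)|\le C\eta^{-1/2}$. Integration along vertical and horizontal segments completes the proof.
\end{proof}

\subsection{The universal staircase}

\begin{proof}[Proof of Theorem \ref{t.stair}]
Proposition \ref{p.holder} applies to $f=\Phi$ and gives the H\"older continuity.

(i) The upper bound follows from \eqref{e.mass}, \eqref{e.G3} and $h(\alpha)\le CN_\alpha^{-2}$. The density of $\Delta G$ on $\sigma_\alpha$ is the sum of the two normal derivatives of $G$. By \eqref{e.G2} it is at least $cD_\alpha^{-2/5}t$ for $t<\min\{h(\alpha),D_\alpha/2\}$. Both $h(\alpha)$ and $D_\alpha$ are comparable to $N_\alpha^{-2}$, so integration gives the lower bound.

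(ii) By \eqref{e.mass} and \eqref{e.G3}, the mass of $\Delta G$ in $\{t\le\tau\}$ is at most $C\tau^{1/3}$ per period. Remove from one period the interiors of the $I_\alpha$ with $N_\alpha\le N$. At most $CN^2$ intervals $J_j$ remain, and $\Im\Phi\le CN^{-2}$ on them. So $\sum|J_j|\le CN^{-2/3}$, and H\"older's inequality gives
\[
\sum|J_j|^{3/4}\le(CN^2)^{1/4}(CN^{-2/3})^{3/4}\le C.
\]
Thus $\dim_H\Ca\le\frac34$.

For the lower bound let $A_\kappa=\{\theta:|\theta-\alpha|\ge\kappa N_\alpha^{-2}\text{ for all }\alpha\}$. By Jarn\'ik's theorem \cite{J} the badly approximable numbers have dimension one, so $\dim_HA_\kappa\to1$ as $\kappa\to0$. Let $\theta\in A_\kappa$ and let $\tau>0$ be small. Apply \eqref{e.cover} at $\theta+\frac\tau2+it$ with $t=\kappa\tau/10$. With $\phi=\theta+\frac\tau2-\alpha$ we get $N_\alpha^2(\phi^2+t^2)\le2t$. If $|\phi|\ge\tau/2$, then $\kappa\le N_\alpha^2|\theta-\alpha|\le2N_\alpha^2|\phi|$, so $\kappa|\phi|\le4t<\kappa\tau/2$, which is absurd. Hence $\alpha\in(\theta,\theta+\tau)$ and $N_\alpha^2\le20/(\kappa\tau)$. By (i), the preimages of $\theta$ and $\theta+\tau$ under $\Theta$ are at least $c_\kappa\tau^{8/5}$ apart. So $\Theta$ is locally $\frac58$-H\"older on $\Theta^{-1}(A_\kappa)\subset\Ca$, and $\dim_H\Ca\ge\frac58\dim_HA_\kappa$.

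(iii) Consider the two quarter-discs of radius $h(\alpha)$ in $\Hp$ with vertex $\alpha$. The subharmonic function $G$ vanishes on their straight sides, so $G\le C_\alpha|\omega-\alpha|^2$ near $\alpha$. Let $x=|\Theta(\xi)-\alpha|>0$ be small. By Lemma \ref{l.arith}, the other slits within distance $x$ of $\alpha$ have height at most $CN_\alpha^2x^2\le x$. Thus $\Phi$ maps the interval between $\xi$ and $I_\alpha$ into $B_{2x}(\alpha)$. By \eqref{e.mass} the length of this interval is at most $C_\alpha x^2$.
\end{proof}

\section{Optimal regularity}\label{s.reg}

\subsection{Boundary behavior of the gradient}
Define $\Ga(p)=G(\arg p+i\log|p|)$, with $\Ga(0)=0$. This function is continuous and subharmonic, and it vanishes exactly on $\Ha$. Since $\nabla u$ is antiholomorphic, $\Ga(\nabla u)$ is subharmonic in $\Omega$.

We use the following blow-ups. Let $z_j\in\Omega$ with $d_j=\dist(z_j,\Gamma)\to0$, and put $U_j(\zeta)=u(z_j+d_j\zeta)/d_j$. By Lemma \ref{l.linear} and Remark \ref{r.basic}, a subsequence converges locally uniformly to a Lipschitz supersolution $U$ on $\R^2$. We have $U(0)>0$, and $U$ vanishes somewhere on the unit circle. Let $V$ be the component of $\{U>0\}$ containing $0$. Then $U$ is harmonic in $V$, and $\nabla U_j\to\nabla U$ locally uniformly in $V$.

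\begin{lemma}\label{l.upper}
$\Ga(\nabla u(z))\to0$ as $z\to\Gamma$ in $\Omega$.
\end{lemma}
\begin{proof}
Suppose that the upper limit is $M>0$, and blow up along a sequence which attains it. Then $\Ga(\nabla U)\le M$ in $V$ with equality at $0$, so $\Ga(\nabla U)\equiv M$. The set $\{\Ga=M\}$ has empty interior, so by the open mapping theorem $\nabla U$ is a constant $p\notin\Ha$ in $V$. Thus $U$ agrees in $V$ with an affine function $\ell$, and $V=\{\ell>0\}$. But then $\ell$ touches $U$ from below on $\partial V$, which gives $p\in\Ha$.
\end{proof}

\begin{lemma}\label{l.lower}
$\liminf|\nabla u(z)|\ge1$ as $z\to\Gamma$ in $\Omega$.
\end{lemma}
\begin{proof}
Otherwise there is a blow-up with $|\nabla U(0)|<1$. By Lemma \ref{l.upper}, $\nabla U(V)\subset\Ha$. This image is a point or an open set, and the interior of $\Ha$ is the unit disc. So $|\nabla U|<1$ throughout $V$.

Let $\chi\ge0$ be Lipschitz with compact support. The inequality \eqref{e.inward} is scale invariant, so it applies to $U_j$ and $\psi_j=\min\{U_j,\,2U1_V,\,\chi\}$. These functions are uniformly Lipschitz and vanish outside $V$. On each compact subset of $V$ they equal $\min\{U_j,\chi\}$ for large $j$. Fatou's lemma and dominated convergence give $|V\cap\{U<\chi\}|\le\int_V|\nabla\min\{U,\chi\}|^2$, and hence
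\[
\int_{V\cap\{U<\chi\}}(1-|\nabla U|^2)\le\int|\nabla\chi|^2 .
\]
A logarithmic cutoff makes the right side arbitrarily small while $\chi>U$ on $B_1(0)$. This is a contradiction.
\end{proof}

\subsection{Conformal coordinates}

\begin{proof}[Proof of Theorem \ref{t.reg}]
Choose a neighborhood $W_0\Subset W$ of $\Gamma$ with $\frac12\le|\nabla u|\le C$ in $\Omega\cap W_0$. Let $\delta>0$ be smaller than the minimum of $u$ on the compact set $\overline\Omega\cap\partial W_0\subset\Omega$. Then $u$ is a proper submersion from $W_0\cap\{0<u<\delta\}$ onto $(0,\delta)$. This set is therefore a finite union of annuli, each foliated by level curves.

On one annulus let $u^*$ be a harmonic conjugate of $u$, with period $L$. It is strictly monotone on each level curve, so $w=-u^*+iu$ maps the annulus conformally onto $(\R/L\Z)\times(0,\delta)$. Let $Z$ be the inverse map, and define on the strip $0<\eta<\delta$ the holomorphic function
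\[
f=\theta+it,\qquad\theta=\arg\nabla u(Z),\qquad t=\log|\nabla u(Z)| .
\]
Then
\begin{equation}\label{e.Z}
u(Z(w))=\eta,\qquad Z'=-ie^{if},\qquad\theta_\xi=t_\eta .
\end{equation}
The functions $G(f)$ and $\max\{-t,0\}$ are bounded, periodic and subharmonic. By Lemmas \ref{l.upper} and \ref{l.lower} they tend to $0$ as $\eta\to0$, so both are at most $C\eta$. Proposition \ref{p.holder} shows that $f$ is $C^{1/2}$ up to $\eta=0$, where it satisfies
\begin{equation}\label{e.bc}
0\le t\le h(\theta).
\end{equation}
By \eqref{e.Z}, $Z$ is $C^{1,\frac12}$ up to $\eta=0$ and $Z'\ne0$. The curves $Z(\R)$, one for each annulus, cover $\Gamma$.

A point of $\Gamma$ has finitely many preimages under these maps. A half-neighborhood of each preimage is mapped onto one side of a $C^{1,\frac12}$ graph, where $u=\Im Z^{-1}$ is $C^{1,\frac12}$. These one-sided domains are disjoint. So there are at most two of them, and two must have opposite normals.
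\end{proof}

\section{Structure of the free boundary}\label{s.structure}

We fix one annulus and keep the notation \eqref{e.Z}. On the real axis $\theta$ is the angle of the inner normal, and arc length is $ds=e^{-t}d\xi$. Since $Z$ is periodic, $f$ is not constant.

\subsection{Convex and concave parts}

\begin{lemma}\label{l.sign}
All but finitely many points of $\R/L\Z$ have a half-neighborhood $B_r^+$ in which $t$ does not vanish.
\end{lemma}
\begin{proof}
By the maximum principle, the nodal set $\{t=0\}$ contains at most one simple closed curve in the cylinder. Decrease $\delta$ so that it contains none. Then $t$ is analytic on the top circle $\eta=\delta$ and has finitely many zeros there.

By \eqref{e.bc} and the minimum principle, each component of $\{t<0\}$ borders an arc of the top circle on which $t<0$. If $P$ is a component of $\{t>0\}$, then $f(P)$ is an open subset of $\Hp$, so $G(f)$ is positive somewhere in $P$. The function $G(f)$ is subharmonic, and it vanishes where $t=0$ or $\eta=0$. Hence $P$ borders an arc of the top circle on which $t>0$. It follows that $\{t\ne0\}$ has finitely many components.

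In the open cylinder the nodal set is a locally finite forest without leaves. By Euler's formula, a subforest with $m$ ends and no leaves cuts the cylinder into at least $m/2$ pieces. So the nodal set has finitely many ends, and finitely many edges.

Consider an edge which approaches $\eta=0$. If its cluster set contained an interval, then $t$ would vanish there and extend by odd reflection. At some point of the interval we would have $t_\eta\ne0$, and the edge could not accumulate at that point. So each such edge converges. The finitely many limits form the exceptional set.
\end{proof}

Let $J\subset\R$ be a component of the complement of the exceptional set. Suppose first that $t<0$ just above $J$. Then $t=0$ on $J$ by \eqref{e.bc}, so $f$ extends analytically, and $\theta_\xi=t_\eta<0$ by Hopf's lemma. Thus $Z(J)$ is an analytic, strictly concave arc on which $|\nabla u|=1$.

From now on suppose that $t>0$ just above $J$.

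\begin{lemma}\label{l.mono}
The function $\theta$ is nondecreasing on $J$.
\end{lemma}
\begin{proof}
Near a point of $J$ where $t>0$, condition \eqref{e.bc} allows only countably many boundary values of $\theta$. So $\theta$ is locally constant there, and $t$ extends harmonically by even reflection. The even extension of $t$ to a neighborhood of $J$ is therefore continuous, nonnegative, and harmonic where it is positive. Hence it is subharmonic. Since $t_\eta=\theta_\xi$, its distributional Laplacian is $2\,d\theta$ on $J$.
\end{proof}

Let $J^\circ$ be the set of $\xi\in J$ for which $\theta(\xi)$ is interior to $\theta(J)$. This is an open interval, possibly empty. The rest of $J$ consists of at most two intervals on which $\theta$ is constant, and $Z$ maps them to segments.

\subsection{Facets}

\begin{lemma}\label{l.facet}
Let $\alpha\in\theta(J^\circ)$ be a rational angle and $I=\{\xi\in J:\theta(\xi)=\alpha\}$. Then $f(I)=\sigma_\alpha$.
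\end{lemma}
\begin{proof}
The set $I$ is a compact interval, a priori perhaps a point. Its endpoints are limits of points where $\theta$ is not a rational angle, so $t=0$ there. It remains to show that $\max_It=h(\alpha)$.

Suppose that $\max_It<h(\alpha)$. Let $\ell$ be the affine function with gradient $e^{h(\alpha)+i\alpha}$ which vanishes on $Z(I)$. By \eqref{e.Z},
\[
\partial_\xi(\ell\circ Z)=e^{h(\alpha)-t}\sin(\theta-\alpha),\qquad
\partial_\eta(\ell\circ Z)=e^{h(\alpha)-t}\cos(\theta-\alpha).
\]
Take a thin rectangle $R=I'\times(0,\eta_0)$, where $I'$ is a small open neighborhood of $I$. Then $\ell\circ Z>0$ on $\overline{I'}\setminus I$ by Lemma \ref{l.mono}, and $\partial_\eta(\ell\circ Z)>1$ on $\overline R$. So $\ell\circ Z>\eta=u\circ Z$ on $\overline R\setminus I$. For small $\ep>0$ we therefore have $\ell-\ep>u$ on the images of the top and lateral sides of $R$.

The function $(\ell-\ep)_+$ is a supersolution. Replace $u$ by $\min\{u,(\ell-\ep)_+\}$ in $Z(R)$. The result is continuous, and it is a supersolution by Remark \ref{r.basic}. It vanishes at the points of $Z(R)$ near $Z(I)$, which contradicts minimality.
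\end{proof}

\begin{lemma}\label{l.factor}
Let $\xi_0\in J^\circ$ and $t(\xi_0)=0$. Then $f=\Phi\circ g$ near $\xi_0$, where $g$ is holomorphic in a full neighborhood of $\xi_0$, and $g$ is real with $g'>0$ on the real axis.
\end{lemma}
\begin{proof}
Let $\mu\ge0$ be the restriction of $d\theta$ to a small interval about $\xi_0$. Subtracting a Poisson integral from $\theta$ and reflecting the remainder, we get
\[
t_\eta=\theta_\xi=\frac1\pi\int\frac{\eta\,d\mu(s)}{(\xi-s)^2+\eta^2}+O(\eta)\quad\text{near }\xi_0 .
\]
Write $\mu_r=\mu((\xi_0-r,\xi_0+r))$. If $\mu_r=O(r^2)$, this formula gives $t(\xi_0+i\eta)=O(\eta^2\log\frac1\eta)$, contrary to Hopf's lemma. So $\mu_r/r^2$ is unbounded as $r\to0$. In particular $\theta$ is not constant near $\xi_0$. As $\xi_0$ was any zero of $t$ in $J^\circ$, we have $t>0$ in the interior of each interval $I$ of Lemma \ref{l.facet}.

For a suitable small $r$ the same formula gives
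\[
\Re f'=\theta_\xi\ge\eta\Big(\frac{\mu_r}{5\pi r^2}-C\Big)>0\quad\text{in }B_r^+(\xi_0).
\]
Integrating $f'$ along segments, we see that $f(B_r^+(\xi_0))$ is disjoint from $\Sigma=f((\xi_0-r,\xi_0+r))$.

We claim that $f$ maps a smaller half-disc into $\Da$. Suppose that $\theta(\xi_0)$ is not a rational angle. Then $\theta$ is not constant on either side of $\xi_0$, since otherwise $f$ would be constant on an interval. By Lemma \ref{l.facet}, $\Sigma$ contains all slits near $f(\xi_0)$, and the claim follows from $t>0$.

Suppose next that $\theta(\xi_0)=\alpha$. Then $\xi_0$ is an endpoint of $I$, say the right one. The set $\Sigma$ contains a lower portion of $\sigma_\alpha$ and all slits just to its right. The image of a small half-disc is connected, lies in $\Hp$ near $\alpha$, misses $\Sigma$, and contains points with $\theta>\alpha$. So it lies to the right of $\sigma_\alpha$, and the claim follows again.

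Now $g=\Phi^{-1}\circ f$ has imaginary part $G(f)>0$, which vanishes on the real axis. Schwarz reflection and Hopf's lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.structure}]
By Lemma \ref{l.factor}, $\theta=\Theta\circ g$ near each point of $J^\circ$ where $t=0$. Near the other points $\theta$ is a constant rational angle, and such a representation is trivial. Arc length is a $C^1$ function of $\xi$ with positive derivative, so $Z(J^\circ)$ is a staircase. This proves the first statement.

If $K$ is convex, then so is the support of $u$ by \cite{FS}. A harmonic function with distinct constant values on the two sides of a convex ring has convex level curves and no critical points \cite{L}. So the coordinate $w$ covers the whole ring, and $t_\eta=\theta_\xi\ge0$. The inequality is strict because $\theta_\xi$ is harmonic and $\theta(w+L)=\theta(w)+2\pi$. Hence $t>0$ in the strip, and $J=J^\circ=\R$.
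\end{proof}

\begin{remark}\label{r.global}
In the convex case $\Re f'>0$ in the whole strip, and $f(\R)=\partial\Da$ by Lemma \ref{l.facet}. As above, $f$ then maps the strip into $\Da$. So $g=\Phi^{-1}\circ f$ is defined in the whole strip, and $g(w+L)=g(w)+2\pi$.
\end{remark}

\section{The limit shape of the boundary sandpile}\label{s.sand}

Let $u^{\rho,a}$ be the least supersolution of \eqref{e.main} which equals $a$ on $K=\overline{B_\rho(0)}$.

\begin{lemma}\label{l.point}
The curve $Z_*$ bounds a convex domain $\Omega_*$. If $\rho\to0$ and $a=\log\frac1\rho+O(1)$, then $u^{\rho,a}$ converges to the Green function $u_*$ of $\Omega_*$, pointwise off $\{0\}\cup\partial\Omega_*$.
\end{lemma}
\begin{proof}
Write $L=2\pi m$ and rescale $w$ to have period $2\pi$. Then $u(Z)=m\eta$ and $Z'=-ime^{if}$ in the strip $0<\eta<T=a/m$. By \eqref{e.bc} the length of $\Gamma$ is comparable to $m$. The support of $u$ is convex and has the symmetries of the square, so it lies between $B_{cm}(0)$ and $B_{Cm}(0)$. Comparing conformal moduli gives $T=\log(m/\rho)+O(1)$. Since $mT=\log\frac1\rho+O(1)$, it follows that $m\to1$ and $T\to\infty$.

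By Remark \ref{r.global}, after a translation in $\xi$,
\[
g(w)=w+\sum_{k\ne0}c_ke^{ikw},\qquad c_{-k}=\overline{c_k}.
\]
On each line $\eta=\text{const}$ in the strip, $\Im g$ is positive and has mean $\eta$. Its $k$-th Fourier coefficient has modulus $|c_k|\sinh(|k|\eta)$, so $|c_k|\le T/\sinh(|k|T)$. Hence $g\to w$ and $f\to\Phi$ locally uniformly on $\overline\Hp$. By central symmetry $Z$ has mean zero over a period. So $Z\to Z_*$ locally uniformly on $\overline\Hp$, where $Z_*$ is defined there by the same integral.

By Hurwitz's theorem $Z_*$ is a univalent function of $e^{iw}$, vanishing at $e^{iw}=0$. Its image $\Omega_*$ is convex because $\Re\Phi'>0$, and $u_*(Z_*(w))=\eta$. The convergence now follows from $u^{\rho,a}(Z(w))=m\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sand}]
The curve $Z_*$ has normal angle $\Theta$ and speed $e^{-\Im\Phi}$, so it is a $C^{1,\frac12}$ staircase.

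We use two estimates from \cite{AS}. The set $\{v_n>0\}$ lies between two discs about the origin with radii comparable to $n$, and the rescaled odometers are uniformly Lipschitz away from the origin. It is therefore enough to identify a subsequential limit $v$ of $v_n(n\,\cdot)/(Q_0n)$. By \eqref{e.sand} and the asymptotics of the lattice potential kernel \cite[Chapter 4]{LL}, $v+\log|z|$ is harmonic near $0$. So there is a constant $C$ such that, with $a_\pm=\log\frac1\rho\pm C$, we have $a_-<v<a_+$ on $\partial B_\rho(0)$ for all small $\rho$.

Fix such a $\rho$. Let $u_n^\pm$ be the least nonnegative lattice function which equals $Q_0na_\pm$ on $\overline{B_{n\rho}(0)}$ and satisfies $\Delta_{\Z^2}u\le1_{\{u=0\}}$ elsewhere. Take $n$ large along the subsequence. In this disc $v_n$ is superharmonic, so it is at least $Q_0na_-$ there. Hence $v_n\ge u_n^-$. Also $v_n\le u_n^+$ at the sites of the disc which have a neighbor outside it. So the function equal to $v_n$ in the disc and to $\min\{v_n,u_n^+\}$ outside satisfies \eqref{e.sand}. Hence $v_n\le u_n^+$ outside the disc.

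The convergence theorem of \cite{FS}, recalled in Section \ref{s.lattice}, now gives
\[
u^{\rho,a_-}\le v\le u^{\rho,a_+}\quad\text{outside }B_\rho(0).
\]
Let $\rho\to0$. By Lemma \ref{l.point} and continuity, $v=u_*$.
\end{proof}

\end{document}
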